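\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\renewcommand{\L}{\mathbb L}
\newcommand{\M}{\mathbb M}
\newcommand{\mO}{\mathcal O}
\newcommand{\mX}{\mathcal X}
\newcommand{\mY}{\mathcal Y}
\newcommand{\mE}{\mathcal E}
\newcommand{\mF}{\mathcal F}
\newcommand{\mV}{\mathcal V}
\newcommand{\fU}{\mathfrak U}
\newcommand{\fl}{\mathfrak l}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\spf}{Spf}
\DeclareMathOperator{\rk}{rk}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{conjecture*}{Conjecture}
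\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Monodromy of de Rham local systems in large residue characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Liu and Zhu conjectured that a de Rham $\Z_p$-local system becomes semistable at all classical points on a finite \'etale cover. We prove this for smooth algebraic varieties of any dimension, proper or not, when $p$ exceeds a bound that depends only on the rank and on an algebraic family containing the variety. There is no condition on the reduction of the variety, on the ramification of the base field, or on the Hodge--Tate weights. The result follows from a stronger one: after a base extension, the local system has $\ell$-adic companions with the same inertial type and the same monodromy operator at every classical point. We also show that crystallinity can be tested at a bounded number of points. The main step realizes the $p$-adic monodromy of all the stalks as the monodromy of one complex local system along explicit loops.
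\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection*{Main results on potential semistability}

This article concerns the variation of $p$-adic monodromy in a geometric family of Galois representations. By a \emph{$p$-adic field} we mean a complete discretely valued extension $K$ of $\Q_p$ whose residue field $k$ is algebraic over $\F_p$. Every de Rham representation of $G_K$ is potentially semistable \cite{Ber}. In \cite[Remark 1.4]{LZ}, Liu and Zhu proposed a relative form of this theorem.

\begin{conjecture*}[Liu--Zhu]
Let $\L$ be a de Rham $\Z_p$-local system on a smooth variety $X$ over $K$. Then there is a finite \'etale cover $Y\to X$ such that $\L$ is semistable at every classical point on $Y$.
\end{conjecture*}

Shimizu \cite{Sh} proved the local version of this statement near a classical point. Diao--Moon--Yao \cite{DMY} proved that, on a smooth projective curve, $\L$ becomes semistable on a finite cover, which may be ramified. Du \cite{Du} proved the local version in every dimension, near every point of the adic space. Both papers point out that they do not obtain a global finite \'etale cover.

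It is useful to compare with the $\ell$-adic situation, for an odd prime $\ell\ne p$. If $\M$ is a $\Z_\ell$-local system with potentially unipotent stalks, then inertia acts unipotently at all points on the cover that trivializes $\M/\ell$. This argument has no direct $p$-adic counterpart. For odd $p$, the pro-$p$ part of the cyclotomic character of $\Q_p$ is not semistable over any of the fields that its reductions modulo $p^n$ cut out. So the cover has to come from somewhere other than $\L/p^n$, and in dimension at least two there is no general supply of finite \'etale covers.

Our first result is that the conjecture holds in all dimensions once $p$ is large. Throughout the introduction, we fix a smooth separated morphism
\[
\mF\longrightarrow S
\]
of schemes of finite type over $\Q$, with geometrically connected fibers. A \emph{member of $\mF$ over $K$} is the fiber over a point of $S(K)$.

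\begin{theorem}\label{thm:LZ}
There is a constant $C$, depending only on $\mF\to S$, with the following property. Let $r\ge1$, let $p>(2r)^{Cr^2}$, and let $X$ be a member of $\mF$ over a $p$-adic field $K$. Then there is a finite \'etale cover $Y\to X$ such that every de Rham $\Z_p$-local system of rank at most $r$ on $X$ is semistable at all classical points on $Y$.
\end{theorem}

Smooth subvarieties of $\mathbb P^n$ of bounded degree are parametrized by a subscheme of finite type of the Hilbert scheme. Hence we obtain

\begin{corollary}
For all $n,d,r$ there is a number $p_0$ such that, for $p>p_0$, the conjecture of Liu--Zhu holds in rank at most $r$ for every smooth geometrically connected closed subvariety of $\mathbb P^n_K$ of degree at most $d$, over every $p$-adic field $K$.
\end{corollary}

\begin{remark}
The hypothesis on $p$ does not force good reduction. The point of $S(K)$ may be arbitrarily close to the boundary of $S$, so the special fiber of a semistable model of $X$ may have arbitrarily many components, meeting in strata of every codimension.
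\end{remark}

\subsection*{Main results on $\ell$-adic companions}

We deduce Theorem \ref{thm:LZ} from the $\ell$-adic argument above, by constructing an $\ell$-adic local system that has the same local monodromy as $\L$.

Suppose that $k=\overline\F_p$, and put $W=W(k)$ and $K_0=W[1/p]$. The \emph{inertial type} of a de Rham representation of $G_K$ is the pair $(\tau,N)$ formed by the Galois action and the monodromy operator on the $K_0$-vector space $D_{\mathrm{pst}}$. The representation is semistable if $\tau$ is trivial, potentially crystalline if $N=0$, and crystalline if both hold, and conversely. A potentially unipotent $\ell$-adic representation has an inertial type $(\tau,N)$ as well. When $\tau$ is tame, the pair is a sum of Jordan blocks twisted by tame characters. We compare $p$-adic and $\ell$-adic tame types through an embedding into $\overline\Q_\ell$ of the field generated over $\Q$ by the roots of unity in $K_0$.

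\begin{theorem}\label{thm:companions}
There is a constant $C$, depending only on $\mF\to S$, with the following property. Let $p>(2r)^{Cr^2}$, and let $X$ be a member of $\mF$ over a $p$-adic field $K$ with residue field $\overline\F_p$. Then there is an extension $K_1/K$ of degree at most $C$ such that, for every de Rham $\Z_p$-local system $\L$ of rank $r$ on $X_{K_1}$ and for infinitely many primes $\ell$, there are an embedding as above and a lisse $\overline\Q_\ell$-sheaf $\M$ on $X_{K_1}$ such that
\begin{enumerate}
\item the monodromy group of $\M$ is a profinite group of order prime to $p$;
\item $\L|_x$ and $\M|_x$ have the same inertial type $(\tau,N)$ for every classical point $x$ on $X_{K_1}$.
\end{enumerate}
\end{theorem}

\subsection*{Rigidity of crystallinity}

Our starting point is the work of Diao--Yao \cite{DY}, who ask to what extent crystallinity is rigid, as being unramified is for $\ell$-adic local systems. They prove that a \emph{semistable} local system is crystalline if it is crystalline at one point above the smooth locus of each component of a semistable special fiber. Theorem \ref{thm:companions} explains the analogy for large $p$: the set of points at which $\L$ is crystalline is the set of points at which $\M$ is unramified. Our method also gives the following rigidity statement. It applies to local systems that are not known to be semistable, and the number of test points does not depend on the reduction.

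\begin{theorem}\label{thm:rigidity}
There is a constant $C$, depending only on $\mF\to S$, with the following property. Let $p>C$, and let $X$ be a member of $\mF$ over a $p$-adic field $K$ with residue field $\overline\F_p$. Then there are an extension $K_1/K$ of degree at most $C$ and a set of at most $C$ classical points on $X_{K_1}$ such that the following holds. If a de Rham $\Z_p$-local system of rank $r<p-1$ on $X_{K_1}$ is crystalline (resp.\ semistable, resp.\ potentially crystalline) at these points, then it is so at all classical points.
\end{theorem}

\subsection*{The strategy of the proof}

For large $p$, semistable reduction in characteristic zero \cite{ALT} lets us deform $X$ to a family $\mX^\circ$ over a $W[u]$-algebra, so that $X$ is the fiber at which $u$ equals a uniformizer $\varpi$. After embedding $W$ in $\C$, we may also view $\mX^\circ$ as a family over a small punctured disc. Let $G$ be the fundamental group of its total space. A classical point $x$ on $X$ deforms along with $X$, and determines a loop $\gamma\in G$. The central result, Theorem \ref{thm:topological}, attaches to $\L$ a representation
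\[
\rho\colon G\longrightarrow\GL_r(\C)
\]
such that, for every $x$, the Jordan form of $\rho(\gamma)$ is the inertial type of $\L|_x$. To construct $\rho$, we show that $\L$ is semistable on local Kummer covers of a model of $X$, and we evaluate the resulting log isocrystals on the fiber $u=0$.

Only the prime-to-$p$ quotients of $G$ can be carried back to $X$. We therefore deform $\rho$, keeping all these Jordan forms, to an $\ell$-adic representation whose image has order prime to $p$. This requires a bound on a field of definition that does not depend on how badly $X$ degenerates. We prove it in \S\ref{sec:companions}.

Several of these ideas have precedents. Deformations in the variable $u$ are used in $p$-adic Hodge theory by Coleman--Iovita \cite{CI} and Andreatta--Iovita \cite{AI}, and the description of $N$ as a residue goes back to Hyodo--Kato \cite{HK}. Lemma \ref{lem:normalform} is a variant of the Riemann--Hilbert correspondence of Kato--Nakayama \cite{KN}. Passing from complex representations to $\ell$-adic ones with prime-to-$p$ image is a device of Esnault--Groechenig \cite{EG} and de Jong--Esnault \cite{dJE}.

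\begin{remark}
We do not prove the conjecture for all $p$. The size of $p$ is used three times: to lift the log special fiber to characteristic zero, to make the inertial types tame, and to find a prime-to-$p$ image. We do not know how to dispense with any of these steps.
\end{remark}

\subsection*{Conventions}
A $\Z_p$-local system on a variety $X$ over $K$ means one on $X^{\mathrm{an}}$. For a finite extension $K'/K$ and $x\in X(K')$, we write $\L|_x$ for the resulting representation of $G_{K'}$. For a log complex analytic space $Y$, the symbol $Y^{\log}$ denotes its Kato--Nakayama space \cite{KN}. If $Y$ is log smooth over $\C$, then $Y^{\log}$ is a topological manifold with boundary, whose interior is the locus of trivial log structure; these two spaces therefore have the same local systems.

\section{Semistable families and their lifts}\label{sec:lifts}

In this section we place $X$ in a one-parameter family over $W$, and we deform its points.

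\subsection{Semistable families}

\begin{definition}\label{def:family}
Let $B$ and $\mY$ be smooth schemes of finite type over $\Z[1/N_0]$, with relative strict normal crossing divisors $D\subset B$ and $E\subset\mY$. A \emph{semistable family} is a proper morphism $f\colon(\mY,E)\to(B,D)$, with geometrically connected fibers over $B-D$, of the following local form. Let $y\in\mY$, and let $t_1,\dots,t_b$ be equations of the components of $D$ through $f(y)$. Then the components of $E$ through $y$ have equations $x_i$, indexed by a set $J=J_0\sqcup J_1\sqcup\dots\sqcup J_b$, such that a Zariski neighborhood of $y$ is smooth over
\begin{equation}\label{eq:chart}
\spec\mO_B[x_i: i\in J]\Big/\Big(\prod_{i\in J_j}x_i-t_j:\ 1\le j\le b\Big).
\end{equation}
The components indexed by $J_0$ are called \emph{horizontal}.
\end{definition}

The divisors give $\mY$ and $B$ log structures and stratifications. By \eqref{eq:chart}, each stratum of $\mY$ is the complement of a relative normal crossing divisor in a smooth proper scheme over a stratum of $B$.

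\begin{proposition}\label{prop:reduction}
Given $\mF\to S$, there are integers $N_0,d_0$ and finitely many semistable families over $\Z[1/N_0]$ with the following property. Let $p\nmid N_0$, and let $X$ be a member of $\mF$ over a $p$-adic field $K$ with residue field $\overline\F_p$. Then, for one of these families, there are an extension $K_1/K$ of degree at most $d_0$ and a point $\beta\in B(\mO_{K_1})$, with generic point outside $D$, such that $X_{K_1}$ is the fiber of $\mY-E$ over $\beta_{K_1}$.
\end{proposition}

\begin{proof}
By noetherian induction we may assume that $S$ is integral, and we may replace it by a dense open subset. By the theorems of Nagata and Hironaka, we may then assume that $S$ is smooth and that $\mF$ is the complement of a relative strict normal crossing divisor in a smooth proper $S$-scheme. Extend the latter to a morphism of proper $\Q$-varieties.

The main theorem of \cite{ALT} provides a proper birational modification of the base by a smooth Deligne--Mumford stack $\mathcal B$, and a projective modification of the proper transform of the total space, such that the new morphism has the form \eqref{eq:chart} for a divisor $E$ containing the preimage of the given boundary. Both modifications are isomorphisms over $S$. Deleting a horizontal component of $E$ preserves \eqref{eq:chart}. So, after shrinking $S$, we may assume that $D$ does not meet $S$ and that the complement of $E$ over $S$ is $\mF$.

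Choose an \'etale surjection $B\to\mathcal B$ and a proper, generically finite surjection $B'\to\mathcal B$, where $B$ and $B'$ are schemes of finite type. Shrink $S$ so that $B'$ is finite flat over it, say of degree $d_0$, and spread everything out over some $\Z[1/N_0]$. A point of $S(K)$ lifts to $B'(K_1)$ with $[K_1:K]\le d_0$, and this point extends over $\mO_{K_1}$ by properness. Its image in $\mathcal B$ lifts to $B$, because $\mO_{K_1}$ is strictly henselian.
\end{proof}

\subsection{Setup and notations}\label{ss:setup}

From now until the end of \S\ref{sec:topological}, unless stated otherwise, we fix a semistable family, a $p$-adic field $K$ with $k=\overline\F_p$, a uniformizer $\varpi$, and a point $\beta\in B(\mO_K)$ with generic point outside $D$. Let $X$ be the fiber of $\mY-E$ over $\beta_K$.

Let $T$ be the spectrum of the henselization of $W[u]$ at $(p,u)$, and let $T^\circ=T[1/u]$. We embed $\spec\mO_K$ in $T$ by $u\mapsto\varpi$. Let $t_1,\dots,t_b$ be equations of the components of $D$ through $\beta_k$, and let $a_j>0$ be the valuation of $t_j(\beta)$. Write $a=(a_1,\dots,a_b)$. Complete the $t_j$ to a system of \'etale coordinates and lift their values at $\beta$ to $W[u]$. Since $T$ is henselian, this extends $\beta$ to a morphism
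\[
T\longrightarrow B,\qquad t_j\longmapsto u^{a_j}\cdot(\text{unit}).
\]
We put
\[
\mX=\mY\times_BT,\qquad \mX^\circ=(\mY-E)\times_BT^\circ,\qquad Z=\mX|_{u=0}.
\]
The fiber of $\mX^\circ$ at $u=\varpi$ is $X$. We give $T$ the log structure defined by $u$, and $\mX$ that of the fiber product.

A \emph{stratum} $\Sigma$ of $Z$ is a connected component of the preimage of a stratum of $\mY$. It is the complement of a relative normal crossing divisor in a connected smooth proper $W$-scheme. Hence the strata of $Z$ correspond bijectively to those of each of its geometric fibers. If $J$ indexes the components of $E$ containing $\Sigma$, we set
\[
\Lambda_{\Sigma,a}=\Big\{(n,e)\in\Z^J\times\Z:\ \sum_{i\in J_j}n_i=ea_j\ \text{ for }1\le j\le b\Big\}.
\]
This is a lattice of rank at most $\dim X+1$. Call $(n,e)$ \emph{positive} if all its entries are positive. The lattice has a basis of positive vectors: complete a primitive positive vector to a basis, and add a large multiple of it to the other basis vectors.

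\subsection{Arcs}

Let $K'/K$ be an extension of degree $e$ with uniformizer $\varpi'$, and choose $g\in W[u']$ with $\varpi=\varpi'^eg(\varpi')$. Define $T'$ like $T$, with variable $u'$, and map it to $T$ by $u\mapsto u'^eg(u')$.

\begin{definition}
An \emph{arc} consists of such data together with a $T$-morphism $\alpha\colon T'\to\mX$ that sends $T'^\circ$ into $\mX^\circ$. We write $x_\alpha\in X(K')$ for its value at $u'=\varpi'$.
\end{definition}

Let $\Sigma$ be the stratum containing the image of the closed point of $T'$. For $i\in J$ we have $\alpha^*x_i=u'^{n_i}\cdot(\text{unit})$, and $(n,e)$ is a positive vector of $\Lambda_{\Sigma,a}$. We call it the \emph{contact vector} of $\alpha$. The $W$-point $\alpha(0)$ given by $u'=0$ lies in $\Sigma$.

\begin{lemma}\label{lem:arcs}
Every point of $X(K')$ is of the form $x_\alpha$. For every stratum $\Sigma$, every positive vector of $\Lambda_{\Sigma,a}$ is the contact vector of an arc through $\Sigma$.
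\end{lemma}

\begin{proof}
On $T'$ we have $t_j=u'^{ea_j}\eta_j$ with $\eta_j$ a unit. A point of $X(K')$ extends to an $\mO_{K'}$-point of $\mX$, at which $x_i=\varpi'^{n_i}\epsilon_i$ with $\epsilon_i$ a unit. Lift the $\epsilon_i$ to units $\tilde\epsilon_i$ on $T'$ with $\prod_{i\in J_j}\tilde\epsilon_i=\eta_j$. Then $x_i=u'^{n_i}\tilde\epsilon_i$ defines a $T'$-point of \eqref{eq:chart}. Since $T'$ is henselian and $\mY$ is smooth over \eqref{eq:chart}, it lifts to an arc through the given point. For the second assertion, take $K'=K(\varpi^{1/e})$, take any units $\tilde\epsilon_i$ with the same products, and lift through a $k$-point of $\Sigma$.
\end{proof}

\section{The fundamental group of the degeneration}\label{sec:group}

Fix an embedding $K_0\hookrightarrow\C$. For $p\nmid n$, let $\zeta_n\in K_0$ be the root of unity that maps to $e^{2\pi i/n}$. For a finite extension $K'/K$, let $\sigma$ denote the generator of the tame quotient of $G_{K'}$ that multiplies $\varpi'^{1/n}$ by $\zeta_n$.

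The scheme $T$ is a limit of \'etale neighborhoods of the section $u=0$ of $\mathbb A^1_W$. So any object of finite presentation over $T$ gives a complex analytic object over a small disc $\Delta$, which we indicate by a subscript. Put
\[
G=\pi_1(\mX^\circ_{\Delta^*}).
\]
An arc $\alpha$ gives a holomorphic map from a small punctured disc to $\mX^\circ_{\Delta^*}$. The image of the positive generator is an element $\gamma_\alpha\in G$, well defined up to conjugacy.

\subsection{Tori}

The morphism $f$ is proper, log smooth and exact. By \cite[Theorem 5.1]{NO}, the map $\mY(\C)^{\log}\to B(\C)^{\log}$ is therefore a topological fiber bundle. Let $s\in B(\C)$ lie on $b$ components of $D$, and let $\mY_s^{\log}$ be the preimage of $s$ in $\mY(\C)^{\log}$. It is a fiber bundle over $(S^1)^b$, so its fundamental group $\Pi$ is an extension
\[
1\longrightarrow\Gamma\longrightarrow\Pi\longrightarrow\Z^b\longrightarrow1 .
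\]
Here $\Gamma$ is the fundamental group of a smooth fiber of $\mY-E$, and is finitely presented.

The fiber of $\mY_s^{\log}$ over a point of $\mY_s$ is $(S^1)^J$. A point of the universal cover of $\mY_s^{\log}$ thus determines a homomorphism $\kappa\colon\Z^J\to\Pi$, which we call a \emph{torus}. Its composite with $\Pi\to\Z^b$ is the surjection $n\mapsto(\sum_{i\in J_j}n_i)_j$. In particular, any two $\Pi$-conjugate tori are $\Gamma$-conjugate. The conjugacy class of $\kappa$ depends only on the connected stratum $\Sigma$ of $\mY_s$ containing the point, and we choose a representative $\kappa_\Sigma$.

\begin{lemma}\label{lem:finite}
As $s$ varies, the data formed by $\Pi\to\Z^b$ and the finite collection of conjugacy classes of the $\kappa_\Sigma$ fall into finitely many isomorphism classes.
\end{lemma}

\begin{proof}
Over a connected stratum of $B(\C)$, the spaces $\mY_s^{\log}$ are the fibers of a fibration. A path in the stratum therefore identifies the groups $\Pi$ at its ends, compatibly with the maps to $\Z^b$. Each stratum of $\mY(\C)$ above it is a fiber bundle, by Ehresmann's theorem for normal crossing pairs. Lifting the path to these strata matches the strata of the two fibers and their tori.
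\end{proof}

A \emph{toric section} is a section $\Z^b\to\Pi$ that factors through a torus. A homomorphism $\Z^b\to\Gamma$ that factors through a torus is called \emph{elementary}. The next lemma is the source of the uniformity in $a$.

\begin{lemma}\label{lem:chain}
For any two toric sections $t,t'$ there are elementary homomorphisms $c_1,\dots,c_l$ such that $t'(v)=c_1(v)\cdots c_l(v)\,t(v)$ for all $v\in\Z^b$.
\end{lemma}

\begin{proof}
The existence of such an expression is an equivalence relation on toric sections. Two sections that factor through the same torus are equivalent. So each point $y$ of the universal cover of $\mY_s^{\log}$ determines an equivalence class. If $y'$ is close to $y$, then by \eqref{eq:chart} the torus of $y'$ is the restriction of the torus of $y$ to a subgroup $\Z^{J'}\subset\Z^J$, which still surjects onto $\Z^b$. Hence the class is locally constant in $y$, and the universal cover is connected.
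\end{proof}

Now let $s$ be the image of $u=0$. The Kato--Nakayama space of $Z(\C)$ is
\[
Z^{\log}=\mY_s^{\log}\times_{(S^1)^b}S^1,
\]
where $S^1\to(S^1)^b$ has degree $a$. Since $\mX_\Delta^{\log}\to\Delta^{\log}$ is a fiber bundle, both inclusions $Z^{\log}\subset\mX_\Delta^{\log}\supset\mX^\circ_{\Delta^*}$ are homotopy equivalences. Consequently
\begin{equation}\label{eq:G}
G=\pi_1(Z^{\log})=\Pi\times_{\Z^b}\Z,\qquad\text{where }\Z\to\Z^b\text{ sends }1\text{ to }a .
\end{equation}
The torus $\kappa_\Sigma$ induces a homomorphism $\Lambda_{\Sigma,a}\to G$. We will use the same symbol for a vector and its image in $G$.

An arc $\alpha$ through $\Sigma$ induces a map on Kato--Nakayama spaces. This map sends the boundary circle to the fiber of $Z^{\log}$ over $\alpha(0)$, with winding numbers $(n,e)$. Thus
\begin{equation}\label{eq:loop}
\gamma_\alpha\ \text{ is conjugate in $G$ to the contact vector of }\alpha .
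\end{equation}

\subsection{Prime-to-$p$ quotients}

\begin{proposition}\label{prop:transport}
Let $\rho$ be a homomorphism from $G$ to a profinite group $Q$ of order prime to $p$. Then there is a continuous homomorphism $\pi_1^{\textup{\'et}}(X)\to Q$ such that, for every arc $\alpha$, its restriction to $G_{K'}$ along $x_\alpha$ sends $\sigma$ to a conjugate of $\rho(\gamma_\alpha)$.
\end{proposition}

\begin{proof}
By Abhyankar's lemma, $\pi_1^{\textup{\'et}}(T^\circ)=\prod_{\ell\ne p}\Z_\ell(1)$. The positive loop in $\Delta^*$ and the element $\sigma$ for $K$ map to the same topological generator of this group. The same holds for $T'^\circ$ and $K'$.

The $T^\circ$-scheme $\mX^\circ$ is the complement of a relative normal crossing divisor in a smooth proper scheme with geometrically connected fibers. It has a section, obtained by lifting a smooth point of $Z_k$ outside the horizontal components. By \cite[XIII, 4.3 and 4.4]{SGA1} and Riemann's existence theorem, $\pi_1^{\textup{\'et}}(\mX^\circ)$ has a quotient
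\[
\Gamma^{(p')}\rtimes\pi_1^{\textup{\'et}}(T^\circ),
\]
where $\Gamma^{(p')}$ is the prime-to-$p$ completion of $\Gamma$. The section also gives $G=\Gamma\rtimes\Z$. Analytification of finite \'etale covers induces a map $G\to\pi_1^{\textup{\'et}}(\mX^\circ)$, and its composite with the quotient map is the prime-to-$p$ completion on each factor. The restrictions of $\rho$ to $\Gamma$ and $\Z$ extend to these completions, and the extensions are compatible by continuity. So $\rho$ factors through $\pi_1^{\textup{\'et}}(\mX^\circ)$. Restrict it to $X\subset\mX^\circ$. The assertion about $x_\alpha$ follows by pulling back along $\alpha\colon T'^\circ\to\mX^\circ$.
\end{proof}

\section{From de Rham local systems to log connections}\label{sec:connection}

We now attach to a de Rham local system on $X$ a log connection in characteristic zero, whose residues record the inertial types of the stalks.

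\subsection{Results from $p$-adic Hodge theory}

We use the following results. In (b)--(d), $\L$ is a $\Z_p$-local system on the generic fiber of a semistable formal scheme $\fU$.
\begin{enumerate}
\item[(a)] (\cite[Theorem 1.4]{Du}.) Given a de Rham local system on a smooth rigid space and a point of the adic space, there is a finite \'etale cover of a neighborhood of the point on which the local system is semistable at all classical points. We need this only at the Gauss point of a smooth formal scheme, where it also follows from \cite{Oh} and (c).
\item[(b)] (\cite[Theorem 1.1]{GY}.) If $\L$ is semistable at all classical points, then it is semistable.
\item[(c)] (\cite[Theorem 1.1]{DLMS}.) If $\L$ is semistable at the Shilov point of each component of the special fiber, then it is semistable. In particular this holds if $\L$ is semistable over a dense open formal subscheme.
\item[(d)] (\cite[\S\S3.5, 3.6 and 4]{DLMS}.) A semistable $\L$ has an associated locally free $F$-isocrystal $\mE(\L)$ on the absolute log crystalline site of $\fU\otimes\F_p$. Its formation commutes with pullback along morphisms of semistable formal schemes, including changes of base field. For $\fU=\spf\mO_{K'}$, a uniformizer determines a lift $(\spf W,\ \mathbb N\ni1\mapsto0)$ of the log closed point. The value of $\mE(\L)$ on this lift is naturally $D_{\mathrm{st}}(\L)$, and the residue of its log connection is a nonzero rational multiple of $N$.
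\end{enumerate}

\subsection{Tameness}

\begin{lemma}\label{lem:tame}
Let $(\tau,N)$ be the inertial type of a de Rham representation of dimension $r<p-1$ over $\Q_p$. Then $\tau$ is tame, and the order of $\tau(\sigma)$ divides $m_0=\prod_{i=1}^r(p^i-1)$.
\end{lemma}

\begin{proof}
Since $[K_0(\mu_p):K_0]=p-1>r$, the group $\GL_r(K_0)$ has no element of order $p$. Since $\tau(\sigma)$ commutes with the semilinear bijection $\varphi$, its characteristic polynomial has coefficients in $\Q_p$. Its eigenvalues are therefore roots of unity of order prime to $p$ and of degree at most $r$ over $\Q_p$.
\end{proof}

For $p\nmid m$, write $K(m)=K(\varpi^{1/m})$.

\begin{proposition}\label{prop:generic}
Let $\fU=\spf A$ be smooth over $\mO_K$ with irreducible special fiber, and let $\L$ be a de Rham $\Z_p$-local system of rank $r<p-1$ on $\fU_\eta$. Then, for some $m$ prime to $p$, the local system $\L$ is semistable over a nonempty open formal subscheme of $\fU\otimes\mO_{K(m)}$.
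\end{proposition}

\begin{proof}
The generic fibers of the nonempty open formal subschemes of $\fU$ form a neighborhood basis of its Gauss point. By (a), after shrinking $\fU$, there is a finite \'etale Galois cover $Y\to\fU_\eta$, with group $H$, on which $\L$ is pointwise semistable. Let $A'$ be the integral closure of $A$ in $\mO(Y)$. The inertia groups of the primes of $A'$ above $\varpi A$ are conjugate. Let $m$ be the prime-to-$p$ part of their order. After replacing $K$ by $K(m)$ and $Y$ by its base change, these inertia groups are $p$-groups, by Abhyankar's lemma.

If the order of $h\in H$ is not a power of $p$, then its fixed locus in $\spec(A'/\varpi)_{\mathrm{red}}$ contains no generic point. Remove from $\fU$ the images of these loci. An element fixing a classical point $y\in Y$ fixes its specialization, so the stabilizer of $y$ is now a $p$-group. Thus every classical stalk of $\L$ becomes semistable over a Galois extension of $p$-power degree. By Lemma \ref{lem:tame} it is already semistable, and we conclude by (b).
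\end{proof}

\subsection{A semistable modification}\label{ss:modification}

The scheme $\mX$ is singular and has a horizontal boundary, so we modify it before applying (c). Fix an integer $M\ge1$. Let $\mX_1\to\mX$ be the affine morphism obtained by adjoining, for each horizontal component with local equation $x_i$, an element $w_i$ with $x_iw_i=u^M$. Then $\mX_1[1/u]=\mX^\circ$. Let $Z_1\subset\mX_1$ be defined by $u$ and all the $w_i$.

After rescaling the $x_i$ by units, the part of $\mX_1$ above a neighborhood of a point of $\Sigma$ is smooth over
\[
T[x_i\ (i\in J),\ w_i\ (i\in J_0)]\Big/\Big(\prod_{i\in J_j}x_i-u^{a_j},\ \ x_iw_i-u^M\Big).
\]
This is the toric $T$-scheme attached to the lattice polytope
\[
P_\Sigma=\Big\{n\in\R_{\ge0}^J:\ \sum_{i\in J_j}n_i=a_j\ (1\le j\le b),\quad n_i\le M\ (i\in J_0)\Big\}.
\]
We give $\mX_1$ the toric log structure. The map $Z_1\to Z$ is an isomorphism of schemes. It is also an isomorphism on the groups associated with the log structures, since $w_i=u^M/x_i$. Hence it induces a continuous bijection of compact Hausdorff spaces, that is, a homeomorphism
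\begin{equation}\label{eq:Z1}
Z_1^{\log}\cong Z^{\log}.
\end{equation}
Call an arc \emph{$M$-bounded} if its contact vector satisfies $n_i<Me$ for all $i\in J_0$.

\begin{lemma}\label{lem:modification}
There is a proper morphism $\psi\colon\mX'\to\mX_1$, which is an isomorphism over $T^\circ$, such that
\begin{enumerate}
\item $\mX'$ is Zariski locally smooth over $T[z_0,\dots,z_d]/(z_0\cdots z_d-u)$;
\item $Z'=\psi^{-1}(Z_1)_{\mathrm{red}}$ is proper over $W$ and is locally defined by monomials in the $z_i$;
\item every $M$-bounded arc $\alpha$ lifts to $\alpha'\colon T'\to\mX'$, and $\alpha'(0)\in Z'(W)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Order the components of $E$. As integral affine coordinates on $P_\Sigma$, take the $n_i$ with $i\in J_0$ and, for each $j\ge1$, the proper partial sums of the ordered sequence $(n_i)_{i\in J_j}$. Consider the hyperplanes on which one coordinate, or the difference of two coordinates, is an integer. They give the standard triangulation of affine space by unimodular simplices, and $P_\Sigma$ is a union of these simplices. On a face $n_i=0$, each coordinate restricts to a coordinate of the face or to an integer, and each coordinate of the face arises in this way. The triangulations are therefore compatible as $\Sigma$ varies, and the associated toric modifications \cite{KKMS} glue to $\psi$.

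Unimodularity gives (1). Assertion (2) holds because $Z_1$ is proper and is defined by monomials. An $M$-bounded arc lifts to $\mX_1$, with each $w_i$ divisible by $u'$. All monomials pull back to powers of $u'$ times units, so the arc lifts to the toric chart of any simplex containing $n/e$. This gives (3).
\end{proof}

\subsection{The log connection}

Let $\Omega$ be the sheaf of differentials of $\mX'$ over $W$ with log poles along $u=0$. It includes the direction $d\log u$. Log vector fields preserve monomial ideals, so we may speak of vector bundles $V$ on $Z'_{K_0}$ with an integrable connection $\nabla\colon V\to V\otimes\Omega|_{Z'_{K_0}}$. At a geometric point $z$, each $z_i$ vanishing at $z$ gives a residue $A_i\in\mathrm{End}(V|_z)$, and these residues commute.

\begin{proposition}\label{prop:connection}
Let $\L$ be a de Rham $\Z_p$-local system of rank $r<p-1$ on $X$. There is such a pair $(V,\nabla)$ of rank $r$ on $Z'_{K_0}$ with the following properties.
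\begin{enumerate}
\item All eigenvalues of all residues lie in $\Q\cap[0,1)$.
\item Let $\alpha$ be an $M$-bounded arc, let $A_i$ be the residues at $\alpha'(0)$, and let $\nu_i$ be the order of $\alpha'^*z_i$ in $u'$. If $(\tau,N)$ is the inertial type of $\L|_{x_\alpha}$, then $\exp(-2\pi\sqrt{-1}\sum\nu_iA_i)$ is conjugate over $\C$ to $\tau(\sigma)\exp(N)$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: Kummer covers.} The completion of $\mX'\otimes_T\mO_K$ is a semistable formal scheme whose generic fiber is open in $X^{\mathrm{an}}$. Apply Proposition \ref{prop:generic} to each of the finitely many components of its special fiber, and let $m$ be a common multiple, prime to $p$, of the resulting integers. For an affine chart $U\subset\mX'$ as in Lemma \ref{lem:modification}(1), put
\[
U_m=U[y_0,\dots,y_d]/(y_i^m-z_i),
\]
with its action of $\mu=\mu_m^{d+1}$. The function $y_0\cdots y_d$ is an $m$-th root of $u$, and it makes $U_m\otimes_T\mO_K$ a semistable scheme over $\mO_{K(m)}$. At the generic points of its special fiber, this scheme is \'etale over $\mX'\otimes_T\mO_{K(m)}$. By (c), the pullback of $\L$ to its completion is semistable. Let $\mE$ be the associated $F$-isocrystal. It is $\mu$-equivariant by (d).

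\emph{Step 2: evaluation at $u=0$.} Let $Z'_m=U_m\times_{\mX'}Z'$. It is flat over $W$. Its reduction modulo $p$ is a strict closed subscheme of $U_m\otimes_T\mO_K/p$, so we may evaluate $\mE$ on the $p$-adic completion of $Z'_m$. We obtain a $\mu$-equivariant vector bundle $\mV$ of rank $r$ on the rigid generic fiber. It is the base change of the value of $\mE$ on the completed PD envelope of $U_m\otimes_T\mO_K/p$ in $U_m$. Since $U_m$ is formally log smooth over $W$ and $Z'_m$ is defined by monomials, $\mV$ inherits an integrable log connection.

The residue $R_i$ of $\mV$ along $y_i=0$ is nilpotent. Indeed, choose a Frobenius lift $\varphi$ with $\varphi(y_i)=y_i^p$ for all $i$. The isomorphism $\varphi^*\mV\cong\mV$ identifies $p\varphi^*R_i$ with $R_i$. So the $j$-th coefficient $c_j$ of the characteristic polynomial of $R_i$ satisfies $c_j=p^j\varphi(c_j)$. As $\varphi$ preserves integral functions, $c_j=0$ for $j\ge1$.

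\emph{Step 3: descent.} The morphism $Z'_m\to Z'\cap U$ is finite free, so $V_U=\mV^{\mu}$ is a vector bundle with integrable log connection on the rigid generic fiber of the completion of $Z'\cap U$. For a second chart $\widetilde U$, the normalization of $U_m\times_{\mX'}\widetilde U_m$ is an \'etale torsor over each of the two Kummer covers of $U\cap\widetilde U$, under the group of the other. Carrying out Step 2 on it and taking invariants identifies $V_U$ with $V_{\widetilde U}$, by (d). The same construction for three charts gives the cocycle condition. The $V_U$ thus glue to a bundle with connection on $(Z'_{K_0})^{\mathrm{an}}$. Since $Z'$ is proper, it is algebraic by rigid GAGA. This is $(V,\nabla)$.

\emph{Step 4: residues.} Let $z$ be a geometric point. Coordinates that do not vanish at $z$ contribute an \'etale cover and may be ignored, so assume that all $z_i$ vanish at $z$. The restriction of $\mV$ to the fiber of $Z'_m$ over $z$ is free of rank $r$ over $\overline K_0[y]/(y_0^m,\dots,y_d^m)$. The commuting operators $\nabla(y_i\partial/\partial y_i)$ act on it. Since the $R_i$ are nilpotent, its joint generalized eigenspaces are the spaces $y^c\mV_0$ with $c\in\{0,\dots,m-1\}^{d+1}$, where $\mV_0$ maps isomorphically and $\mu$-equivariantly onto the fiber of $\mV$ at $y=0$. Let $\mV_0^c\subset\mV_0$ be the subspace on which $\zeta\in\mu$ acts by $\zeta^{-c}$. Then
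\begin{equation}\label{eq:residue}
V|_z=\bigoplus_c y^c\,\mV_0^c,\qquad A_i=\frac{c_i+R_i}{m}\ \text{ on }\ y^c\,\mV_0^c .
\end{equation}
This shows that $V$ has rank $r$, and proves (1).

\emph{Step 5: stalks.} Let $\alpha$ be $M$-bounded, and choose the chart so that all $z_i$ vanish at the image of the closed point of $T'$. Let $T''$ be obtained from $T'$ by adjoining $u''=u'^{1/m}$, and let $K''=K'(\varpi'^{1/m})$. Units on $T'$ have $m$-th roots, so $\alpha'$ lifts to
\[
\alpha''\colon T''\longrightarrow U_m,\qquad y_i\longmapsto u''^{\nu_i}\cdot(\text{unit on }T').
\]
The element $\sigma\in\Gal(K''/K')$ acts on $T''$ by $u''\mapsto\zeta_mu''$, and $\alpha''$ intertwines this action with that of $(\zeta_m^{\nu_i})_i\in\mu$.

The restriction of $\alpha''$ to $u''=\varpi'^{1/m}$ is an $\mO_{K''}$-point above $x_\alpha$. Its restriction to $u''=0$ is a morphism from $(\spec W,\ 1\mapsto0)$ to $Z'_m$. The two restrictions agree on the log closed point. By (d) and the crystal property, $\L|_{x_\alpha}$ is semistable over $K''$, and its $D_{\mathrm{st}}$ is the space $\mV_0$ at $\alpha'(0)$. Under this identification, $\tau(\sigma)$ is the action of $(\zeta_m^{\nu_i})_i$, and $N$ is a nonzero multiple of $\sum\nu_iR_i$. In particular, $\tau(\sigma)$ acts on $\mV_0^c$ by $\zeta_m^{-\sum\nu_ic_i}$. By \eqref{eq:residue},
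\[
\exp\Big(-2\pi\sqrt{-1}\sum\nu_iA_i\Big)=\tau(\sigma)\exp(\epsilon N)
\]
for some $\epsilon\in\C^\times$. Rescaling $N$ does not change the Jordan form, so (2) follows.
\end{proof}

\section{A topological description of $p$-adic monodromy}\label{sec:topological}

\subsection{Extension of log connections}

\begin{lemma}\label{lem:normalform}
Let $Y$ be a complex manifold with a strict normal crossing divisor, and let $Z'$ be a compact reduced union of strata of the divisor. Let $(V,\nabla)$ be a vector bundle on $Z'$ with an integrable connection valued in $\Omega^1_Y(\log)|_{Z'}$, whose residues have eigenvalues in $\Q\cap[0,1)$. Then $(V,\nabla)$ extends to an integrable log connection on a neighborhood of $Z'$ in $Y$. Near each point $z\in Z'$, the extension is isomorphic to
\begin{equation}\label{eq:normalform}
d+\sum A_i\,d\log z_i,
\end{equation}
where the $A_i$ are the residues at $z$.
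\end{lemma}

\begin{proof}
Complete the equations of the divisor at $z$ to coordinates $z_1,\dots,z_n$ centered at $z$. The local ring of $Z'$ is a quotient of $\C\{z_1,\dots,z_n\}$ by a monomial ideal. Choose positive real numbers $\omega_i$ that are linearly independent over $\Q$, and put $\vartheta=\sum\omega_iz_i\partial/\partial z_i$. In a basis of $V$, write $\nabla(\vartheta)=\vartheta+A$ with $A=\sum_\lambda A_{(\lambda)}z^\lambda$. Then $A_{(0)}=\sum\omega_iA_i$.

The eigenvalues of $\langle\omega,\lambda\rangle+\mathrm{ad}\,A_{(0)}$ have the form $\sum\omega_i(\lambda_i+\epsilon_i)$ with $\epsilon_i\in\Q\cap(-1,1)$. For $\lambda\in\mathbb N^n-\{0\}$ they are nonzero. These operators are therefore invertible, and their inverses are bounded independently of $\lambda$. Lift $A$ to a convergent series on $Y$. The recursion
\[
P_{(0)}=1,\qquad\big(\langle\omega,\lambda\rangle+\mathrm{ad}\,A_{(0)}\big)P_{(\lambda)}=-\sum_{0\ne\lambda'\le\lambda}A_{(\lambda')}P_{(\lambda-\lambda')}
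\]
defines a series $P$, which converges by the method of majorants. In the basis given by $P$, we have $\nabla(\vartheta)=\vartheta+A_{(0)}$.

If $z_i$ is an equation of the divisor, write $\nabla(z_i\partial/\partial z_i)=z_i\partial/\partial z_i+B_i$. Integrability gives $(\vartheta+\mathrm{ad}\,A_{(0)})B_i=0$, so $B_i$ is constant and equals $A_i$. For the other coordinates, write $\nabla(\partial/\partial z_i)=\partial/\partial z_i+B_i$. Then $(\vartheta+\omega_i+\mathrm{ad}\,A_{(0)})B_i=0$, so $B_i=0$. Thus $\nabla$ has the form \eqref{eq:normalform}, and this formula extends it locally to $Y$.

The same argument puts any integrable log connection on $Y$ with such residues in the form \eqref{eq:normalform}. The same eigenvalue computation shows that a horizontal map between two connections of this form is a constant matrix intertwining the residues, whether we work on $Z'$ or on $Y$. So the germs of the extensions are unique up to unique isomorphism, and they glue on a neighborhood of the compact set $Z'$.
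\end{proof}

\subsection{The complex representation}

We can now prove the main technical result. It applies in the setup of \S\ref{ss:setup}, with no condition on $p$ other than $r<p-1$.

\begin{theorem}\label{thm:topological}
Let $\L$ be a de Rham $\Z_p$-local system of rank $r<p-1$ on $X$. There is a representation $\rho\colon G\to\GL_r(\C)$ such that, for every arc $\alpha$,
\begin{equation}\label{eq:main}
\rho(\gamma_\alpha)\ \text{ is conjugate to }\ \tau(\sigma)\exp(N),
\end{equation}
where $(\tau,N)$ is the inertial type of $\L|_{x_\alpha}$. Moreover, $\rho(\lambda)^{m_0}$ is unipotent for every $\Sigma$ and every $\lambda\in\Lambda_{\Sigma,a}$.
\end{theorem}

\begin{proof}
Fix $M$, and let $(V,\nabla)$ be as in Proposition \ref{prop:connection}. The space $\mX'_\Delta$ is a complex manifold in which $u=0$ is a strict normal crossing divisor. By Lemma \ref{lem:normalform}, $(V,\nabla)$ extends to a neighborhood of $Z'(\C)$ in $\mX'_\Delta$. Since $\psi$ is proper, this neighborhood contains $\psi^{-1}(\mathcal N)$ for an open neighborhood $\mathcal N$ of $Z_1(\C)$ in $\mX_{1,\Delta}$. Since $\psi$ is an isomorphism where $u\ne0$, the horizontal sections form a local system on $\mathcal N\cap\{u\ne0\}$. This local system extends to $\mathcal N^{\log}$. Restrict it to $Z_1^{\log}$. By \eqref{eq:Z1} and \eqref{eq:G}, we obtain a representation $\rho_M$ of $G$.

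Let $\alpha$ be $M$-bounded. Its lift maps the Kato--Nakayama space of a small disc into $\mathcal N^{\log}$. The boundary circle represents $\gamma_\alpha$, and is homotopic to a small circle in the punctured disc. By \eqref{eq:normalform}, the monodromy along the latter is conjugate to $\exp(-2\pi\sqrt{-1}\sum\nu_iA_i)$. So Proposition \ref{prop:connection}(2) shows that $\rho_M$ satisfies \eqref{eq:main} for all $M$-bounded arcs.

The group $G$ is finitely generated, so $\mathrm{Hom}(G,\GL_r(\C))$ is a complex variety. Each condition \eqref{eq:main} defines a constructible subset. Only countably many distinct subsets occur, because $G$ is countable and so is the set of quasi-unipotent Jordan forms. Any finitely many of these subsets contain $\rho_M$ for large $M$. Since $\C$ is uncountable, they all have a common point $\rho$.

If $\lambda$ is positive, then $\rho(\lambda)^{m_0}$ is unipotent by Lemma \ref{lem:arcs}, \eqref{eq:loop} and Lemma \ref{lem:tame}. The last assertion follows, because positive vectors generate the abelian group $\Lambda_{\Sigma,a}$.
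\end{proof}

\subsection{Rigidity of crystallinity}

\begin{proof}[Proof of Theorem \ref{thm:rigidity}]
Take $C\ge N_0,d_0$. By Proposition \ref{prop:reduction}, after replacing $K$ by $K_1$ we are in the setup of \S\ref{ss:setup}. For each stratum $\Sigma$, choose a basis of positive vectors of $\Lambda_{\Sigma,a}$, and choose arcs with these contact vectors. The test points are the classical points underlying the corresponding $x_\alpha$. By Lemma \ref{lem:finite}, their number is bounded in terms of $\mF\to S$.

Let $\rho$ be attached to $\L$ by Theorem \ref{thm:topological}. If $\L$ is crystalline (resp.\ semistable, resp.\ potentially crystalline) at the test points, then $\rho$ sends the chosen bases to trivial (resp.\ unipotent, resp.\ finite order) matrices. These matrices commute within each basis, so the same holds for every element of every $\Lambda_{\Sigma,a}$. We conclude by Lemma \ref{lem:arcs}, \eqref{eq:loop} and \eqref{eq:main}.
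\end{proof}

\section{Companions and the conjecture of Liu--Zhu}\label{sec:companions}

It remains to replace $\rho$ by a representation to which Proposition \ref{prop:transport} applies.

\subsection{Bounding the field of definition}

Fix the data $\Pi\to\Z^b$ and $(\kappa_\Sigma)$ of Lemma \ref{lem:finite}. For $a\in\Z^b$, write $G_a=\Pi\times_{\Z^b}\Z$ as in \eqref{eq:G}. The point of the next proposition is that its bound depends on neither $a$ nor $m$.

\begin{proposition}\label{prop:field}
There is a constant $C_1$, depending only on these data, with the following property. Let $a\in\Z^b$ and $r,m\ge1$, and let $\rho\colon G_a\to\GL_r(\C)$ be a representation such that $\rho(\lambda)^m$ is unipotent for all $\Sigma$ and all $\lambda\in\Lambda_{\Sigma,a}$. Then there is a number field $F\subset\C$ containing $\mu_m$, with
\[
[F:\Q(\mu_m)]\le(2r)^{C_1r^2},
\]
such that for all but finitely many primes $\fl$ of $F$ there is a representation $\rho_\fl\colon G_a\to\GL_r(\mO_{F_\fl})$ for which $\rho_\fl(\lambda)$ and $\rho(\lambda)$ have the same Jordan form for all $\Sigma$ and $\lambda$.
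\end{proposition}

\begin{proof}
\emph{Step 1: a presentation of $G_a$.} Fix a finite presentation of $\Gamma$, a toric section $t$, and for each $\Sigma$ a splitting $s_\Sigma\colon\Z^b\to\Z^J$. Put $t_\Sigma=\kappa_\Sigma s_\Sigma$. By Lemma \ref{lem:chain}, for each generator $g$ of $\Gamma$ and each $\Sigma$ we can write
\[
g\,t(v)\,g^{-1}=w_g(v)\,t(v),\qquad t_\Sigma(v)=w_\Sigma(v)\,t(v)\qquad(v\in\Z^b).
\]
Here $w_g(v)$ and $w_\Sigma(v)$ are fixed finite products of terms $h^{v_j}$, in which $h$ is a value of an elementary homomorphism. Let $\mathcal H\subset\Gamma$ be the finite set formed by these elements $h$ and by the images of a basis of $\ker(\Z^J\to\Z^b)$ for each $\Sigma$. None of these choices involves $a$.

Put $\theta=(t(a),1)$ and $\theta_\Sigma=(t_\Sigma(a),1)$. Then $G_a=\Gamma\rtimes\langle\theta\rangle$ is generated by $\Gamma$ and $\theta$ subject to
\begin{equation}\label{eq:relations}
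g\theta g^{-1}=w_g(a)\,\theta,\qquad\text{and we have}\qquad\theta_\Sigma=w_\Sigma(a)\,\theta .
\end{equation}
Each $\Lambda_{\Sigma,a}$ has a basis that maps into $\mathcal H'=\mathcal H\cup\{\theta_\Sigma\}_\Sigma$. Each $h\in\mathcal H'$ is conjugate in $G_a$ to an element of some $\Lambda_{\Sigma,a}$, so the eigenvalues of $\rho(h)$ lie in $\mu_m$. Let $D_h$ be a diagonal matrix with these eigenvalues.

\emph{Step 2: equations of bounded degree.} Introduce unknown $r\times r$ matrices $X_g$ and $X_\theta$ for the generators, and $P_h$, $N_h$ for $h\in\mathcal H'$, together with unknowns for the inverses of $X_g$, $X_\theta$ and $P_h$. For $n\in\Z$ put
\[
Q_h(n)=P_hD_h^nP_h^{-1}\sum_{i<r}\frac{n^iN_h^i}{i!}.
\]
Its entries are polynomials over $\Q(\mu_m)$ of degree at most $r+1$, whatever $n$ is. Impose the following equations.
\begin{enumerate}
\item The designated inverses are inverses, $N_h^r=0$, and $N_h$ commutes with $P_hD_hP_h^{-1}$. It follows that $Q_h(n)=Q_h(1)^n$.
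\item The $X_g$ satisfy the relations of $\Gamma$. For $h\in\mathcal H$, the matrix $Q_h(1)$ is the value of a fixed word representing $h$.
\item Both identities in \eqref{eq:relations} hold, with $h^{a_j}$ replaced by $Q_h(a_j)$ and $\theta_\Sigma$ by $Q_{\theta_\Sigma}(1)$.
\end{enumerate}
A solution in a field of characteristic zero defines a representation $\rho'$ of $G_a$. For $\lambda\in\Lambda_{\Sigma,a}$, the matrix $\rho'(\lambda)$ is a product of a bounded number of commuting matrices $Q_h(n)$, so its eigenvalues lie in $\mu_m$. Using this expression for $\rho'(\lambda)$, impose also the conditions
\begin{enumerate}
\item[(4)] $\rk(\rho'(\lambda)-\zeta)^i\le\rk(\rho(\lambda)-\zeta)^i$ for all $\Sigma$, $\lambda\in\Lambda_{\Sigma,a}$, $\zeta\in\mu_m$ and $1\le i\le r$.
\end{enumerate}
They are given by the vanishing of minors. We obtain a closed subscheme $\mathcal R$ of an affine space over $\Q(\mu_m)$ of dimension $\nu\le C_2r^2$, defined by polynomials of degree at most $\delta=C_2r^3$, where $C_2$ depends only on the fixed data. The Jordan decompositions of the $\rho(h)$ give a complex point of $\mathcal R$ with $\rho'=\rho$.

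\emph{Step 3: components.} The scheme $\mathcal R_\C$ has at most $\delta^\nu$ irreducible components. Indeed, an irreducible variety of degree $e$ and dimension $n$ meets $\mathcal R_\C$ in at most $e\delta^n$ components. This follows by induction on $n$: if the variety is not contained in $\mathcal R_\C$, cut it with one equation that does not vanish on it and apply B\'ezout's inequality.

Let $\mathcal W$ be a component containing the point given by $\rho$. The Galois group of $\Q(\mu_m)$ permutes the components, so $\mathcal W$ comes from a geometrically integral variety over a field $F$ with $[F:\Q(\mu_m)]\le\delta^\nu\le(2r)^{C_1r^2}$, for a suitable $C_1$. By semicontinuity of the rank, all inequalities in (4) are equalities at the generic point of $\mathcal W$. They then determine the Jordan forms.

\emph{Step 4: integral points.} By the Lang--Weil estimate, for all but finitely many $\fl$ the closure of $\mathcal W$ in affine space over $\mO_F$ has a smooth point over the residue field of $\fl$. By Hensel's lemma, its lifts form a nonempty open subset of the $\fl$-adic manifold $\mathcal W^{\mathrm{sm}}(F_\fl)$, consisting of integral points. Each of the countably many proper closed $F$-subvarieties of $\mathcal W$ meets it in a nowhere dense subset. By Baire's theorem, some integral point lies over the generic point of $\mathcal W$. This point defines $\rho_\fl$.
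\end{proof}

\subsection{The proofs of the main theorems}

Let $N_0$ and $d_0$ be as in Proposition \ref{prop:reduction}. By Lemma \ref{lem:finite}, one constant $C_1$ works in Proposition \ref{prop:field} for all the semistable families involved and for all $s$. Choose $C\ge d_0$ so large that
\[
(2r)^{Cr^2}\ \ge\ N_0+1+r\,(2r)^{C_1r^2}\qquad\text{for all }r\ge1 .
\]

\begin{proof}[Proof of Theorem \ref{thm:companions}]
By Proposition \ref{prop:reduction}, after replacing $K$ by $K_1$ we are in the setup of \S\ref{ss:setup}, and $r<p-1$. Let $\rho$ be given by Theorem \ref{thm:topological}, and apply Proposition \ref{prop:field} with $m=m_0$. Since $p\nmid m_0$, we have
\[
[F(\mu_p):F]\ \ge\ \frac{p-1}{[F:\Q(\mu_{m_0})]}\ >\ r .
\]
The extension $F(\mu_p)/F$ is cyclic, so infinitely many primes $\fl\nmid p$ of $F$ are inert in it. If $q$ is the norm of such a prime, then the order of $q$ modulo $p$ exceeds $r$. Hence $p$ does not divide $\#\GL_r(\F_q)$, and the profinite group $\GL_r(\mO_{F_\fl})$ has order prime to $p$.

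For all but finitely many of these $\fl$, we may thus apply Proposition \ref{prop:transport} to $\rho_\fl$. We obtain a lisse sheaf $\M$ on $X$ that satisfies (1). Extend $F\to F_\fl$ to an embedding of $\overline\Q\subset\C$ into $\overline\Q_\ell$. Let $x\in X(K')$, and write $x=x_\alpha$. The representation $\M|_x$ is tame, and $\sigma$ acts on it by a conjugate of $\rho_\fl(\gamma_\alpha)$. By \eqref{eq:loop} and \eqref{eq:main}, this matrix has the Jordan form of $\tau(\sigma)\exp(N)$, where $(\tau,N)$ is the inertial type of $\L|_x$. This is (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:LZ}]
By adding constant summands, we may consider only local systems of rank exactly $r$. Suppose first that $k=\overline\F_p$. We may replace $K$ by $K_1$.

Given $\L$, choose $\M$ as in the preceding proof, with $\ell$ odd, and let $Y_\L\to X$ be the finite \'etale cover that trivializes its lattice modulo $\ell$. For a classical point $y$ on $Y_\L$, the Galois group of $y$ acts on $\M|_y$ by matrices congruent to $1$ modulo $\ell$. A root of unity congruent to $1$ modulo $\ell$ equals $1$. So the part $\tau$ of the inertial type of $\M|_y$ is trivial. The same then holds for $\L|_y$, which is therefore semistable.

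Next we remove the dependence on $\L$. For each $\L$, choose $\rho$ as in Theorem \ref{thm:topological}. The semisimplification of $\rho$ on $\Lambda_{\Sigma,a}$ is a sum of $r$ characters with values in $\mu_{m_0}$. There are only finitely many possibilities for these characters. By \eqref{eq:loop} and \eqref{eq:main}, they determine $\tau$ at every point of $X(K')$, for every $K'$. Choose one $\L$ for each possibility that occurs. The fiber product $Y$ of the corresponding covers $Y_\L$ has the required property.

For a general $K$, let $\breve K$ be the completion of its maximal unramified extension $K^{\mathrm{ur}}$. We have constructed a finite \'etale cover of $X_{\breve K}$. The fields $K^{\mathrm{ur}}$ and $\breve K$ have the same absolute Galois group, and in characteristic zero the geometric fundamental group is invariant under extension of algebraically closed fields. Hence the cover descends to $X_{K^{\mathrm{ur}}}$, and then to a finite \'etale cover $Y$ of $X_{K_2}$ for some finite unramified extension $K_2/K$. Semistability of a Galois representation can be checked on the inertia group, so the composite $Y\to X$ has the required property.
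\end{proof}

\end{document}
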